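\documentclass{article}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{cite}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\X}{\mathbb{X}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divergence}{div}

\title{Global Classical Solutions of Master Equations for Mean Field Games with Volatility Control and Common Noise}
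\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the master equation of a mean field game with common noise, in which the players control their drift and the whole matrix of their idiosyncratic volatility, is classically well posed on every time interval. The state space is a torus of any dimension, the couplings are smooth and Lasry-Lions monotone, and the Hamiltonian is smooth, concave and uniformly elliptic. Neither strict monotonicity nor strict concavity is required. The main obstacle is that the Bellman equation of a player is a fully nonlinear backward stochastic PDE, to which the Evans-Krylov theorem does not apply. We obtain a modulus of continuity for the Hessian of its solution whenever the optimal coefficients depend little on a short initial piece of the common noise, and we deduce this property from the integral form of the monotonicity condition. A second use of monotonicity gives the uniform Lipschitz continuity in the measure variable.
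\end{abstract}

\noindent\textbf{MSC codes.} 35K55, 35Q89, 35R15, 49N80, 60H15, 91A16

\section{Introduction}
Mean field games (MFG) were introduced by Lasry-Lions \cite{LL} and Huang-Malham\'e-Caines \cite{HMC} to describe equilibria among a continuum of small players. The master equation of Lions \cite{Lions} governs the equilibrium cost as a function of time, of the state of one player and of the distribution of the others. It is especially important when the players share a common noise, since their distribution is then a random state variable. When only the drift is controlled, the global classical theory with common noise is developed in \cite{CDLL,CD}.

In many models, such as portfolio choice, the players also control their volatility. The Hamiltonian $H(x,p,\Gamma)$ then depends on the Hessian $\Gamma$ of the value function. With a common noise $B^0$ of intensity $\beta\geq0$, the MFG system on the torus $\T$ reads
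\begin{equation}\label{intro system}
\left\{\begin{aligned}
&d\mu_t=\Big[\sum_{i,j}\partial_{ij}(a^{ij}_t\mu_t)-\divergence(b_t\mu_t)+\frac{\beta^2}{2}\Delta\mu_t\Big]dt-\beta\,\partial_x\mu_t\cdot dB^0_t,\\
&du_t=-\Big[H(x,\partial_xu_t,\partial_{xx}u_t)+F(x,\mu_t)+\frac{\beta^2}{2}\Delta u_t+\beta\divergence v_t\Big]dt+v_t\cdot dB^0_t,\\
&(b_t,a_t)=(\partial_pH,\partial_\Gamma H)(x,\partial_xu_t,\partial_{xx}u_t),\qquad \mu_{t_0}=\mu,\qquad u_T=G(\cdot,\mu_T).
\end{aligned}\right.
\end{equation}
Existence of equilibria with controlled volatility is studied by probabilistic methods in \cite{Lacker,BT}. Fully nonlinear MFG systems without common noise are treated in \cite{CJK,IR,SS}. The works \cite{JT,BHTY,BH} use the stochastic maximum principle, under convexity and monotonicity conditions adapted to it.

The subject of this paper is the corresponding master equation. Writing $JV:=(\partial_xV,\partial_{xx}V)$, it is
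\begin{equation}\label{master}
\left\{\begin{aligned}
&\partial_tV+H(x,JV)+F(x,\mu)+\frac{\beta^2}{2}\tr(\partial_{xx}V)+\mathcal{M}V=0,\\
&V(T,x,\mu)=G(x,\mu),
\end{aligned}\right.
\end{equation}
where
\begin{equation}\label{nonlocal}
\begin{aligned}
\mathcal{M}V(t,x,\mu):={}&\int_{\T}\Big[\partial_pH\big(\tilde x,JV(t,\tilde x,\mu)\big)\cdot\partial_\mu V(t,x,\mu,\tilde x)\\
&\qquad+\tr\Big(\partial_\Gamma H\big(\tilde x,JV(t,\tilde x,\mu)\big)\,\partial_{\tilde x\mu}V(t,x,\mu,\tilde x)\Big)\Big]\mu(d\tilde x)\\
&+\frac{\beta^2}{2}\tr\int_{\T}\int_{\T}\Big[(\partial_{\tilde x\mu}V+2\partial_{x\mu}V)(t,x,\mu,\tilde x)+\partial_{\mu\mu}V(t,x,\mu,\tilde x,\bar x)\Big]\mu(d\tilde x)\mu(d\bar x).
\end{aligned}
\end{equation}
The closest earlier result is due to Mou-Zhang-Zhou \cite{MZZ}, who proved global well-posedness under Lasry-Lions monotonicity when there is no common noise. Their paper is written on the real line, and they state that it extends to higher dimensions. They develop a local in time theory for more general master equations in \cite{MZZlocal}. To our knowledge, global classical well-posedness under Lasry-Lions monotonicity has remained open when volatility control and common noise are both present.

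Global solutions of master equations are usually built in three steps, see for instance \cite{GMMZ}:
\begin{itemize}
\item[Step 1:] prove that a solution inherits the monotonicity of the data;
\item[Step 2:] deduce an a priori Lipschitz bound in the measure variable;
\item[Step 3:] iterate a local existence theorem whose time step is controlled by that bound.
\end{itemize}
Step 2 relies on a priori regularity in $x$, which normally comes from the Bellman equation alone. When $\beta=0$, it can be obtained from the theorem of Evans and Krylov \cite{Evans,Krylov82}. When $\beta>0$, the second equation of (\ref{intro system}) is a stochastic Hamilton-Jacobi-Bellman (HJB) equation in the sense of Peng \cite{Peng}, and its martingale term prevents a pathwise use of that theorem. For such equations with controlled diffusion, weak and viscosity solutions are constructed in \cite{Qiu17,Qiu26}. The Schauder theory of \cite{LTY} applies to them when the diffusion is not controlled. These results do not give a modulus of continuity for the equilibrium diffusion matrix $a_t$.

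We obtain the missing regularity from monotonicity. The starting point is the idea of Liu-Liu-Mou-Sun \cite{LLMS}, who treat mean field games of controls (see also \cite{JM}). They carry out Steps 1 and 2 by comparing two solutions of the MFG system through the integral form of monotonicity, so that the master equation is never differentiated. In our setting this comparison needs only a bound on $\partial_{xx}u$, and no continuity. It shows that the equilibrium coefficients $(b,a)$ after time $t_0+\tau$ are almost independent of the common noise on $[t_0,t_0+\tau]$. We prove that this weak property is enough for an estimate of Evans-Krylov type. Once that estimate is available, the same comparison gives Step 2.

The results of the paper are the following.
\begin{itemize}
\item For fully nonlinear stochastic HJB equations, we bound the Hessian (Proposition \ref{C11}) and give it a modulus of continuity when the optimal coefficients are insensitive to short pieces of the noise (Theorem \ref{EK}).
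\item We show that Lasry-Lions monotonicity implies this insensitivity. This yields a priori bounds on all derivatives of $V$ in $x$ (Theorem \ref{x regularity}) and on its Lipschitz constant in $\mu$ (Theorem \ref{Lipschitz}).
\item We prove the global classical well-posedness of (\ref{master}) for all $d\geq1$, $T>0$ and $\beta\geq0$ (Theorem \ref{global}). No smallness, strict monotonicity, strict concavity or potential structure is assumed.
\end{itemize}
As in \cite{CDLL}, we work on the torus, with smoothing couplings and an uncontrolled additive common noise.

Section 2 contains the setting, the assumptions and the linear estimates that we quote. Section 3 treats the stochastic HJB equation. The monotonicity inequality is proved in Section 4, and it is used twice in Section 5 to get the a priori estimates. Section 6 constructs local solutions and extends them to $[0,T]$.

\section{Preliminaries}
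\subsection{The probability spaces and function spaces}
Fix $d\geq1$, $T>0$, $\beta\geq0$ and $0<\lambda\leq\Lambda$. Functions on $\T=\R^d/\mathbb{Z}^d$ are identified with periodic functions, and $\mathbb{S}^d$ is the space of symmetric matrices. We write $J\phi:=(\partial_x\phi,\partial_{xx}\phi)$ and $\langle\phi,\nu\rangle:=\int\phi\,d\nu$. For $c=(b,a)$ and $q=(p,\Gamma)$ in $\R^d\times\mathbb{S}^d$, we set $c\cdot q:=b\cdot p+\tr(a\Gamma)$.

Let $B^0$ be the canonical process on the $d$-dimensional Wiener space, with raw filtration $(\cF^0_t)$. Let $B$ be a $d$-dimensional Brownian motion on a second space; we work on the product. The symbol $\E_t$ denotes the expectation computed with the path of $B^0$ on $[0,t]$ frozen. It is defined for every path, and equations involving $\E_t$ are required to hold for every path. When a problem is posed on $[t_0,T]$, the path up to $t_0$ is frozen throughout and $\E:=\E_{t_0}$.

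For an integer $k\geq0$, let $\cH_k:=C^{k+1/2}(\T)$, with norm $\|\cdot\|_k$. Let $\X_k$ be the Banach space of $(\cF^0_t)$-progressively measurable random fields $u_t(x)$ with
\[
\|u\|_k:=\sup_{t,\omega}\|u_t\|_k<\infty ,
\]
and let $\G_k$ be the analogous space of $\cF^0_T$-measurable fields $g(x)$. A field is \emph{smooth} if it belongs to these spaces for all $k$.

A field $c=(b,a)\in\X_0$ is \emph{elliptic} if $\lambda I\leq a\leq\Lambda I$. For each path of $B^0$, the equation
\[
dX_s=b_s(X_s)\,ds+\sqrt{2a_s(X_s)}\,dB_s
\]
then defines a diffusion, which we call the $c$-diffusion. Its transition operators $P^c_{t,s}$ are $\cF^0_s$-measurable. Suppose that $c,w,h$ are smooth and $w_t=\E_t[w_T+\int_t^Th_s\,ds]$. Martingale representation in Sobolev spaces gives $dw_s=-h_s\,ds+v_s\cdot dB^0_s$, up to a modification, with $\E\int\|v_s\|_k^2\,ds<\infty$ for all $k$. Since $B$ and $B^0$ are independent, the It\^o-Wentzell formula reads
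\begin{equation}\label{IW}
d\,w_s(X_s)=(c_s\cdot Jw_s-h_s)(X_s)\,ds+\partial_xw_s(X_s)\cdot\sqrt{2a_s(X_s)}\,dB_s+v_s(X_s)\cdot dB^0_s .
\end{equation}

Let $\cP$ be the set of probability measures on $\T$, and let $S_z\mu$ be the image of $\mu$ under $x\mapsto x+z$. Let $\|\cdot\|_*$ be the norm of the dual of $\cH_2$, and let $\cH_*$ be the closure in that dual of the signed measures with total mass zero. This space is separable. Since $\|\mu-\mu'\|_*\leq W_1(\mu,\mu')$, the set $\cP$ is a compact subset of a translate of $\cH_*$. Translations act isometrically on $\cH_k$ and on $\cH_*$. By Taylor's formula, $z\mapsto S_z\mu$ is twice continuously differentiable for $\|\cdot\|_*$.

Let $A$ be a bounded subset of a Banach space $E$, or of a translate of $E$, and let $Y$ be a Banach space. We denote by $\cC^{0,1}(A;Y)$ the class of Lipschitz maps. Inductively, $\phi\in\cC^{j+1,1}(A;Y)$ if there is $D\phi\in\cC^{j,1}(A;\mathcal{L}(E,Y))$ such that
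\[
\|\phi(y')-\phi(y)-D\phi(y)(y'-y)\|\leq C\|y'-y\|^2,\qquad y,y'\in A.
\]
By induction on $j$, these classes are stable under composition, under bounded bilinear operations and under inversion of operators with uniformly bounded inverses. The usual rules of differentiation hold, and the resulting bounds depend only on the given ones.

\begin{definition}
A function $U:\T\times\cP\to\R$ is regular if $\mu\mapsto U(\cdot,\mu)$ belongs to $\cC^{2,1}(\cP;\cH_k)$ for every $k$.
\end{definition}

For example, $U$ is regular if it has linear functional derivatives up to order three, and $U$ and these derivatives are smooth in all space variables, uniformly in $\mu$. A regular $U$ has the linear functional derivative $\frac{\delta U}{\delta\mu}(\cdot,\mu,\tilde x)=DU(\mu)(\delta_{\tilde x}-\mu)$ and the Lions derivatives
\begin{equation}\label{Lions derivatives}
\partial_\mu U=DU(\mu)(\partial_{\tilde x}\delta_{\tilde x}),\qquad
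\partial_{\tilde x\mu}U=DU(\mu)(\partial_{\tilde x\tilde x}\delta_{\tilde x}),\qquad
\partial_{\mu\mu}U=D^2U(\mu)(\partial_{\bar x}\delta_{\bar x},\partial_{\tilde x}\delta_{\tilde x}).
\end{equation}

\begin{remark}\label{operator norm}
If a regular $U$ is $K$-Lipschitz from $\|\cdot\|_*$ to $\|\cdot\|_2$, then $\|DU(\mu)\nu\|_2\leq K\|\nu\|_*$ for all $\mu\in\cP$ and $\nu\in\cH_*$. This is clear when $\mu$ has a density bounded away from zero and $\nu$ has a bounded density, because $\mu+\epsilon\nu\in\cP$ for small $\epsilon$. The general case follows by density.
\end{remark}

\subsection{Mean field games with volatility control}
Given an $(\cF^0_t)$-adapted flow $(\mu_t)$, a player chooses a control $\alpha$, follows
\[
d\xi_t=\mathfrak{b}(\xi_t,\alpha_t)\,dt+\sigma(\xi_t,\alpha_t)\,dB_t+\beta\,dB^0_t,
\]
and minimizes
\[
\E\Big[G(\xi_T,\mu_T)+\int_{t_0}^T\big(L(\xi_t,\alpha_t)+F(\xi_t,\mu_t)\big)dt\Big].
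\]
The flow is an equilibrium if $\mu_t$ is the law of an optimal state given $\cF^0_t$. The Hamiltonian is
\begin{equation}\label{Hamiltonian}
H(x,q):=\inf_\alpha\Big\{\mathfrak{b}(x,\alpha)\cdot p+\frac12\tr\big(\sigma\sigma^\top(x,\alpha)\Gamma\big)+L(x,\alpha)\Big\},\qquad q=(p,\Gamma).
\end{equation}
It is concave in $q$. If it is differentiable, then $(\mathfrak{b},\frac12\sigma\sigma^\top)=\partial_qH$ at any minimizer, and dynamic programming leads to (\ref{intro system}) and (\ref{master}). From now on only $H$, $F$ and $G$ are used.

\subsection{Monotonicity and main assumptions}
\begin{definition}
A continuous function $U:\T\times\cP\to\R$ is Lasry-Lions monotone if
\[
\langle U(\cdot,\mu^1)-U(\cdot,\mu^2),\mu^1-\mu^2\rangle\geq0\qquad\text{for all }\mu^1,\mu^2\in\cP.
\]
\end{definition}

\begin{assumption}\label{FG}
$F$ and $G$ are regular and Lasry-Lions monotone.
\end{assumption}

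\begin{assumption}\label{H}
(i) $H\in C^\infty(\T\times\R^d\times\mathbb{S}^d)$ is concave in $q=(p,\Gamma)$, and $\lambda I\leq\partial_\Gamma H\leq\Lambda I$.\\
(ii) There is $C_0$ such that $|\partial_xH|\leq C_0(1+|p|+|\Gamma|)$.\\
(iii) For each $R>0$ there is $L^H(R)$ such that, whenever $|p|\leq R$,
\[
|\partial_pH|+|\partial_{xq}H|\leq L^H(R),\qquad |\partial_{xx}H|\leq L^H(R)(1+|\Gamma|).
\]
\end{assumption}
Assumption \ref{H} is in force in the rest of the paper.

\begin{remark}
Here is an example in which the whole diffusion matrix is controlled. Take $\alpha=(b,a)$ with $b\in\R^d$ and $\lambda I\leq a\leq\Lambda I$, and let $\mathfrak{b}=b$ and $\sigma=\sqrt{2a}$. For a smooth $A:\T\to\mathbb{S}^d$, set
\[
L=\tfrac12|b|^2+\tr\big[A(x)a+(a-\lambda I)\log(a-\lambda I)+(\Lambda I-a)\log(\Lambda I-a)\big].
\]
Up to a constant, $H=-\frac12|p|^2+\tr\varphi(\Gamma+A(x))$ with $\varphi(s)=\lambda s-(\Lambda-\lambda)\log(1+e^{-s})$, and Assumption \ref{H} holds. It still holds if the drift control is removed.
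\end{remark}

\subsection{The master equation and the MFG system}\label{system section}
\begin{definition}
A function $V$ on $[T_0,T]\times\T\times\cP$ is a classical solution if $V$ and the derivatives appearing in (\ref{master})-(\ref{nonlocal}) are jointly continuous and (\ref{master}) holds everywhere. It is admissible if, in addition, $JV$ is Lipschitz in $(x,\mu)$, with the distance $W_1$ on $\cP$, uniformly in $t$.
\end{definition}

Following \cite{CDLL}, we write (\ref{intro system}) in the frame that moves with the common noise. Given $(t_0,z,\mu)\in[0,T]\times\R^d\times\cP$, put $Z_t:=z+\beta(B^0_t-B^0_{t_0})$. The HJB equation becomes
\begin{equation}\label{HJB}
u_t=\E_t\Big[g+\int_t^T\big(H(\cdot+Z_s,Ju_s)+f_s\big)ds\Big],\qquad t\in[t_0,T].
\end{equation}
For $u\in\X_2$ and a progressively measurable $\cP$-valued process $m$, define
\[
c[u]_t:=\partial_qH(\cdot+Z_t,Ju_t),\qquad f[m]_t:=F(\cdot+Z_t,S_{Z_t}m_t),\qquad g[m]:=G(\cdot+Z_T,S_{Z_T}m_T).
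\]
The pair $(u,m)$ solves the \emph{MFG system from} $(t_0,z,\mu)$ if
\begin{equation}\label{system}
u\text{ solves (\ref{HJB}) with }(f,g)=(f[m],g[m]),\qquad\text{and}\qquad m_t=(P^{c[u]}_{t_0,t})^*\mu .
\end{equation}

An admissible classical solution $V$ on $[T_0,T]$ produces such a pair for every $t_0\geq T_0$. Indeed, for each path of $B^0$, consider the McKean-Vlasov equation with initial law $\mu$, marginal laws $m_t$ and coefficients
\[
(b_t,a_t)(x)=\partial_qH\big(x+Z_t,JV(t,x+Z_t,S_{Z_t}m_t)\big).
\]
Its drift and volatility are Lipschitz in the state and in the law, so it is well posed. Set
\begin{equation}\label{decoupling}
u_t:=V(t,\cdot+Z_t,S_{Z_t}m_t).
\end{equation}
By uniqueness, freezing the path up to time $t$ gives the pair constructed from $(t,Z_t,m_t)$. By It\^o's formula along conditional laws \cite[II, Theorem 4.17]{CD}, the drift of $u_t(x)$ is $\partial_tV+\frac{\beta^2}{2}\tr(\partial_{xx}V)+\mathcal{M}V$. Hence (\ref{master}) implies (\ref{system}).

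\subsection{Linear estimates}
We quote four known results. Part (i) is the Schauder estimate for coefficients measurable in time \cite{Lorenzi,KP}; the case $k\geq1$ follows by differentiation. Part (ii) is the $W^{1,2}_p$ estimate of \cite{Krylov07}, for large $p$, followed by the Sobolev embedding. Part (iii) is the Krylov-Safonov estimate \cite{KS}. Part (iv) is Krylov's lower bound on occupation times, see \cite{Krylov12} and \cite[Section 3]{Krylov21}; a dilation in space reduces it to $R=1$.

\begin{proposition}\label{linear}
Let $c=(b,a)$ be a deterministic elliptic field on $[t_0,T]$, and consider
\begin{equation}\label{linear PDE}
\bar w_t=\phi+\int_t^T(c_s\cdot J\bar w_s+h_s)\,ds .
\end{equation}
The constants below depend only on $d,T,\lambda,\Lambda,\sup|b|$ and on the quantities indicated.

(i) If $c,h$ are bounded in $\cH_k$ and $\phi\in\cH_{k+2}$, then (\ref{linear PDE}) has a unique solution bounded in $\cH_{k+2}$, namely $\bar w_t=P^c_{t,T}\phi+\int_t^TP^c_{t,s}h_s\,ds$. With $C$ depending on $k$ and $\|c\|_k$,
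\[
\|\bar w\|_{k+2}\leq C(\|\phi\|_{k+2}+\|h\|_k).
\]

(ii) $\|\bar w\|_1\leq C(\|\phi\|_2+\sup|h|)$, with $C$ depending on a modulus of continuity of $a$ in $x$.

(iii) There are $\gamma\in(0,1)$ and $C$ such that
\[
|P^c_{t,s}\phi(y)-P^c_{t,s}\phi(y')|\leq C\sup|\phi|\,\big(|y-y'|/\sqrt{s-t}\big)^\gamma .
\]

(iv) Let $X$ be the $c$-diffusion in $\R^d$ started from $(t_0,x)$. For $R\geq1$ and $t_0+2r^2\leq T$, let
\begin{equation}\label{cylinder}
Q:=[t_0+r^2,t_0+2r^2]\times\{y:|y-x|<Rr\}.
\end{equation}
For each $\epsilon>0$ there is $\kappa>0$, depending on $\epsilon$ and $R$, such that $\E\int\mathbf{1}_A(s,X_s)\,ds\geq\kappa r^2$ for every Borel set $A\subset Q$ with $|A|\geq\epsilon|Q|$.
\end{proposition}

\begin{lemma}\label{occupation}
In the setting of Proposition \ref{linear}, for $\epsilon\in(0,1)$ and $R\geq1$ there are constants $C_{\epsilon,R},C_\epsilon\geq1$ such that, for all Borel $\psi:[t_0,T]\times\T\to[0,1]$ and all $\mu\in\cP$,
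\begin{align}
\frac1{|Q|}\int_Q\psi&\leq\epsilon+\frac{C_{\epsilon,R}}{r^2}\,\E\int_{t_0+r^2}^{t_0+2r^2}\psi_s(X_s)\,ds,\label{occupation local}\\
\int_{t_0}^T\int_{\T}\psi&\leq\epsilon+C_\epsilon\int_{t_0}^T\langle\psi_s,(P^c_{t_0,s})^*\mu\rangle\,ds.\label{occupation global}
\end{align}
\end{lemma}
\begin{proof}
If $\{\psi>\epsilon/2\}$ fills at most the fraction $\epsilon/2$ of $Q$, the mean of $\psi$ is at most $\epsilon$. Otherwise Proposition \ref{linear}(iv) bounds the expectation in (\ref{occupation local}) from below by $\kappa\epsilon r^2/2$, while the mean is at most $1$. This proves (\ref{occupation local}).

For (\ref{occupation global}) it suffices to take $\mu=\delta_x$. The times before $t_0+\epsilon/2$ contribute at most $\epsilon/2$. The remaining times and one period cell are covered by cylinders (\ref{cylinder}) with $r^2\geq\epsilon/4$ and $R=2\sqrt{d/\epsilon}$. Their number and their volumes are bounded in terms of $d,T,\epsilon$. Apply (\ref{occupation local}) to each of them, with a sufficiently small number in place of $\epsilon$.
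\end{proof}

\begin{lemma}\label{linear BSPDE}
Let $c\in\X_k$ be elliptic, $h\in\X_k$ and $\phi\in\G_{k+2}$. The equation
\[
w_t=\E_t\Big[\phi+\int_t^T(c_s\cdot Jw_s+h_s)\,ds\Big]
\]
has a unique solution $w=:\cR^c(h,\phi)$ in $\X_2$. It is given by $w_t=\E_t\bar w_t$, where $\bar w$ solves (\ref{linear PDE}) path by path. In particular, the estimates (i) and (ii) of Proposition \ref{linear} hold for $w$.
\end{lemma}
\begin{proof}
The field $\bar w$ is measurable, since it is obtained from the heat equation by the method of continuity. As $c_s$ is $\cF^0_s$-measurable, $\E_t[c_s\cdot J\bar w_s]=\E_t[c_s\cdot J\E_s\bar w_s]$ for $t\leq s$. Thus $\E_t\bar w_t$ is a solution.

Let $w\in\X_2$ be a solution with zero data, and let $w^\epsilon,c^\epsilon$ be mollifications in $x$. Then $w^\epsilon$ solves the equation with coefficient $c^\epsilon$, zero terminal value and a source bounded by $C\epsilon^{1/2}$. Formula (\ref{IW}) along the $c^\epsilon$-diffusion gives $|w^\epsilon|\leq C\epsilon^{1/2}$. Hence $w=0$.
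\end{proof}

\section{The regularity of the stochastic HJB equation}
In this section $f$ and $g$ are given smooth fields with $\|f\|_3,\|g\|_3\leq M$, and $u\in\X_2$ solves (\ref{HJB}) on $[t_0,T]$. We write $c=(b,a):=c[u]$. Unless stated otherwise, constants depend only on $d,T,\beta,H,M$. The first lemma reduces all estimates to a bound and a modulus of continuity for $Ju$.

\begin{lemma}\label{bootstrap}
The field $u$ is smooth. For each $k$, the norm $\|u\|_k$ is bounded in terms of $k,d,T,H$, finitely many norms of $f$ and $g$, $\sup|Ju|$, and a modulus of continuity in $x$ of $\partial_{xx}u$ that is uniform in $(t,\omega)$.
\end{lemma}
\begin{proof}
Suppose that $u\in\X_{k+2}$. A difference quotient of $u$ in $x$ solves a linear equation as in Lemma \ref{linear BSPDE}. Its coefficient is an average of values of $\partial_qH$, and its source is an average of values of $\partial_xH$ plus a difference quotient of $f$. Both are bounded in $\X_k$, uniformly in the increment. Therefore $u\in\X_{k+3}$, with a bound in terms of $\|u\|_{k+2}$ and the data.

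It remains to bound $\|u\|_2$. The equation bounds $\sup|u|$. Moreover $\partial_iu=\cR^c(\partial_{x_i}H+\partial_if,\partial_ig)$, so Proposition \ref{linear}(ii) bounds $\|\partial_iu\|_1$.
\end{proof}

\subsection{The bound on the Hessian}
Let $v=(v^1,\dots,v^d)$ be the martingale integrand of $u$, and let $X$ be the $c$-diffusion started from some $(t,x)$. Define
\[
q_s=(p_s,\Gamma_s):=Ju_s(X_s),\qquad q^i_s:=J\partial_iu_s(X_s),\qquad\zeta^i_s:=Jv^i_s(X_s),
\]
\[
\mathsf{H}_s:=H(X_s+Z_s,q_s),\qquad\Theta_s:=1+\sum_i\big(|q^i_s|^2+|\zeta^i_s|^2\big)\geq1+|\Gamma_s|^2 .
\]
Differentiate (\ref{HJB}) once and twice in $x$, and apply (\ref{IW}). The martingale part of $dq$ is
\begin{equation}\label{martingale part}
\sum_iq^i\,(\sqrt{2a}\,dB)_i+\sum_i\zeta^i\,dB^{0,i},
\end{equation}
and the drifts are
\begin{equation}\label{drift q}
\begin{gathered}
\operatorname{drift}(p)=-\partial_xH-\partial_xf,\qquad\operatorname{drift}(\Gamma_{ij})=-\partial_{qq}H[q^i,q^j]-\Xi_{ij},\\
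\Xi_{ij}:=\partial_{x_iq}H\cdot q^j+\partial_{x_jq}H\cdot q^i+\partial_{x_ix_j}H+\partial_{ij}f.
\end{gathered}
\end{equation}
Here the derivatives of $H$ are evaluated at $(X_s+Z_s,q_s)$. Next apply It\^o's formula to $\mathsf{H}$. The second order terms produced by $B$ are
\[
\sum_{i,j}a_{ij}\big(\partial_{qq}H[q^i,q^j]+\Xi_{ij}-\partial_{ij}f\big),
\]
and they cancel against $\tr(a\operatorname{drift}(\Gamma))$ except for the term in $f$. The two terms $\pm\,b\cdot\partial_xH$ also cancel. What remains is
\begin{equation}\label{drift H}
\operatorname{drift}(\mathsf{H})=-c\cdot Jf+\frac12\sum_i\partial_{qq}H[\zeta^i,\zeta^i]+\beta\sum_i\partial_{x_iq}H\cdot\zeta^i+\frac{\beta^2}{2}\tr(\partial_{xx}H).
\end{equation}
All stochastic integrals here and below are true martingales, because $u$ is smooth.

\begin{proposition}\label{C11}
We have $|Ju|\leq C$ and $\E_t\int_t^T\Theta_s\,ds\leq C$. Moreover, for $t\leq s\leq T$,
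\begin{equation}\label{one sided}
|p_t-\E_tp_s|\leq C\sqrt{s-t},\qquad\Gamma_t\leq\E_t\Gamma_s+C\sqrt{s-t}\,I,\qquad\mathsf{H}_t\geq\E_t\mathsf{H}_s-C\sqrt{s-t}.
\end{equation}
\end{proposition}
\begin{proof}
By (\ref{martingale part}), (\ref{drift q}) and Assumption \ref{H}(ii), the drift of $|p|^2$ is at least
\[
2\lambda|\Gamma|^2-C|p|(1+|p|+|\Gamma|)\geq-C(1+|p|^2).
\]
So $e^{Cs}(1+|p_s|^2)$ is a submartingale, and $|\partial_xu|\leq C$. We can now use Assumption \ref{H}(iii). Together with concavity, it gives, for every unit vector $e$,
\begin{equation}\label{drift bounds}
|\operatorname{drift}(p)|\leq C\Theta^{1/2},\qquad\operatorname{drift}(e\cdot\Gamma e)\geq-C\Theta^{1/2},\qquad\operatorname{drift}(\mathsf{H})\leq C\Theta^{1/2}.
\end{equation}

Fix $[t',t'']\subset[t_0,T]$, and let $K$ be one plus the supremum of $|Ju|$ over this interval, over $x$ and over all paths. Choose finitely many linear forms $\ell(q)$, each equal to some $p_i$ or some $e\cdot\Gamma e$, that span the dual of $\R^d\times\mathbb{S}^d$. On $[t',t'']$ we have $0\leq\ell(q)+K\leq2K$. By (\ref{martingale part}) and (\ref{drift bounds}), the drift of $\sum_\ell(\ell(q)+K)^2$ is at least
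\[
C^{-1}(\Theta-1)-CK\Theta^{1/2}\geq(2C)^{-1}\Theta-C'K^2 .
\]
Hence $\E_t\int_t^{t''}\Theta_s\,ds\leq CK^2$ for $t\in[t',t'']$. By (\ref{drift bounds}) and the Cauchy-Schwarz inequality, (\ref{one sided}) holds on $[t',t'']$ with $CK$ in place of $C$.

Let $K'':=1+\sup|Ju_{t''}|$. Taking $s=t''$, we get $\Gamma_t\leq NI$ and $\mathsf{H}_t\geq-N$, where $N:=C(K''+K\sqrt{t''-t'})$. Ellipticity then gives
\[
\lambda\tr(NI-\Gamma_t)\leq H(x+Z_t,p_t,NI)-\mathsf{H}_t\leq CN .
\]
Thus $|\Gamma_t|\leq CN$. The starting point and the frozen path were arbitrary, so
\[
K\leq CK''+CK\sqrt{t''-t'} .
\]
If $t''-t'\leq(2C)^{-2}$, then $K\leq2CK''$. A bounded number of such steps, starting from $T$, yields $|Ju|\leq C$. The other assertions follow by taking $[t',t'']=[t_0,T]$.
\end{proof}

\subsection{The continuity of the Hessian}
By a modulus we mean a nondecreasing function $\varpi:(0,\infty)\to[0,\infty)$ with $\varpi(0+)=0$.

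\begin{theorem}\label{EK}
Suppose that the following two conditions hold for a modulus $\varpi$.

(a) For each $\tau\in(0,T-t_0)$ there is a bounded field $\hat c$ on $[t_0+\tau,T]\times\T$, depending only on the increments of $B^0$ after $t_0+\tau$, such that
\[
\E\int_{t_0+\tau}^T\int_{\T}|c_s(y)-\hat c_s(y)|\,dy\,ds\leq\varpi(\tau).
\]

(b) There is a deterministic $\hat g$ with $\|\hat g\|_3\leq M$ and $\E\|g-\hat g\|_{\cH_2}\leq\varpi(T-t_0)$.

\noindent Then $\partial_{xx}u_{t_0}$ has a modulus of continuity that depends only on $d,T,\beta,H,M$ and $\varpi$.
\end{theorem}

As in \cite{Evans,Krylov82}, concavity controls the Hessian from one side and ellipticity turns this into control from both sides. We also use the familiar device of finding a scale on which a bounded energy is small. On that scale $Ju$ is close to a constant, but the constant is random. This creates a loss in Jensen's inequality, and condition (a) serves to remove it.

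\begin{proof}
Shift time so that $t_0=0$, and keep the letter $T$ for the horizon. Fix $\epsilon\in(0,1/2)$. The constants $C$ below do not depend on $\epsilon$ or on the scales chosen in Step 3. For a point $x$, let $X$ start from $(0,x)$, and put $H_0:=H(x+z,\cdot)$. Note that $\E|X_s-x|+\E|Z_s-z|\leq C\sqrt s$.

\emph{Step 1: a criterion.} Let $s\leq\epsilon^2$, and let $\bar q=(\bar p,\bar\Gamma)$ be a random variable such that
\begin{equation}\label{criterion}
|\bar q|\leq C,\qquad\E|q_s-\bar q|\leq C\epsilon,\qquad H_0(\E\bar q)\leq\E H_0(\bar q)+C\epsilon .
\end{equation}
We claim that
\begin{equation}\label{criterion conclusion}
|\partial_{xx}u_0(x)-\E\bar\Gamma|\leq C\epsilon .
\end{equation}
By (\ref{one sided}), $|p_0-\E\bar p|\leq C\epsilon$, the matrix $N:=\E\bar\Gamma+C\epsilon I-\Gamma_0$ is nonnegative for a suitable $C$, and
\[
H_0(q_0)\geq\E\mathsf{H}_s-C\epsilon\geq\E H_0(\bar q)-C\epsilon\geq H_0(\E\bar q)-C\epsilon .
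\]
Therefore $\lambda\tr N\leq H_0(p_0,\Gamma_0+N)-H_0(q_0)\leq C\epsilon$, which proves (\ref{criterion conclusion}).

\emph{Step 2: short horizons.} Choose $\tau_*\in(0,\epsilon^2]$ with $\varpi(\tau_*)\leq\epsilon$. If $T\leq\tau_*$, condition (b) shows that (\ref{criterion}) holds with $s=T$ and $\bar q=J\hat g(x)$. Hence
\begin{equation}\label{short horizon}
|\partial_{xx}u_0(x)-\partial_{xx}u_0(x')|\leq C\epsilon+C|x-x'|\qquad\text{for all }x,x'.
\end{equation}
From now on $T>\tau_*$.

\emph{Step 3: the choice of a scale.} Let $R:=\epsilon^{-1/2}$ and $\eta:=\epsilon/C_{\epsilon,R}\leq\epsilon$, with the constant of (\ref{occupation local}). Write $Q_r$ for the cylinder (\ref{cylinder}). Start from $r_0:=\min\{\epsilon/R,(\tau_*/2)^{1/2}\}$. Given $r_j$, choose $\tau_j\in(0,r_j^2/2]$ such that
\begin{equation}\label{scales}
(\sqrt{\tau_j}/r_j)^\gamma\leq\eta,\qquad\varpi(\tau_j)\leq\epsilon|Q_{r_j}|,
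\end{equation}
and set $r_{j+1}:=(\tau_j/2)^{1/2}$. These numbers depend only on $\epsilon$ and on the quantities listed in the theorem. The intervals $(\tau_j,2r_j^2)$ are disjoint.

Fix two points $x,x'$. By the energy bound of Proposition \ref{C11}, there is $j\leq n:=\lceil C\eta^{-2}\rceil$ such that, with $r:=r_j$ and $\tau:=\tau_j$,
\begin{equation}\label{good scale}
\E\int_\tau^{2r^2}\Theta_s\,ds\leq\eta^2
\end{equation}
for both starting points. Steps 4 to 6 are written for $x$, with $Q:=Q_r$, and apply equally to $x'$.

\emph{Step 4: $Ju$ is nearly constant on $Q$.} Since $q$ is bounded, (\ref{martingale part}) and (\ref{drift q}) show that its drift and the rate of its quadratic variation are bounded by $C\Theta$. It\^o's formula for $|q_s-q_\tau|^2$ and (\ref{good scale}) give
\begin{equation}\label{small increments}
\E|q_s-q_\tau|\leq C\eta,\qquad\tau\leq s\leq2r^2 .
\end{equation}
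Let $\phi:=P^c_{\tau,r^2}Ju_{r^2}$. For each path of $B^0$ the process $X$ is Markov. So $\phi(X_\tau)$ is the conditional expectation of $q_{r^2}$ given $\cF^0_T$ and the path of $B$ up to $\tau$. By (\ref{small increments}), $\E|\phi(X_\tau)-q_\tau|\leq C\eta$. Proposition \ref{linear}(iii), used path by path, and (\ref{scales}) give
\[
\E|\phi(X_\tau)-\phi(x)|\leq C(\sqrt\tau/r)^\gamma\leq C\eta .
\]
Thus $q_\tau$ is within $C\eta$ in $L^1$ of the $\cF^0_T$-measurable variable $\phi(x)$. The same is then true of
\[
\bar q=(\bar p,\bar\Gamma):=\E[q_\tau\,|\,\cF^0_T]=P^c_{0,\tau}Ju_\tau(x).
\]
The last expression shows that $\bar q$ is $\cF^0_\tau$-measurable. By (\ref{small increments}),
\begin{equation}\label{near constant path}
\E|q_s-\bar q|\leq C\eta,\qquad r^2\leq s\leq2r^2 .
\end{equation}
Apply (\ref{occupation local}) path by path to $\psi=|Ju-\bar q|/C$, and take expectations. We obtain
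\begin{equation}\label{near constant}
\E\,\frac1{|Q|}\int_Q|Ju-\bar q|\leq C\epsilon+CC_{\epsilon,R}\,\eta\leq C\epsilon .
\end{equation}

\emph{Step 5: Jensen's inequality is nearly an equality.} Recall that $c_s(y)=\partial_qH(y+Z_s,Ju_s(y))$ and that $r\leq Rr\leq\epsilon$. By (\ref{near constant}),
\[
\E\,\frac1{|Q|}\int_Q|c-\partial_qH_0(\bar q)|\leq C\epsilon .
\]
Let $\hat c_Q$ be the mean over $Q$ of the field in condition (a). Since $Rr<1/2$, the cylinder $Q$ embeds in $[\tau,T]\times\T$. So (\ref{scales}) gives $\E|\partial_qH_0(\bar q)-\hat c_Q|\leq C\epsilon$. Now $\hat c_Q$ is independent of $\cF^0_\tau$, while $\bar q$ is $\cF^0_\tau$-measurable. Conditioning on $\cF^0_\tau$ yields
\[
\E\big|\partial_qH_0(\bar q)-\E\hat c_Q\big|\leq C\epsilon .
\]
By concavity, and because $\E\bar q-\bar q$ is bounded and centered,
\[
H_0(\E\bar q)-\E H_0(\bar q)\leq\E\big[\partial_qH_0(\bar q)\cdot(\E\bar q-\bar q)\big]=\E\big[\big(\partial_qH_0(\bar q)-\E\hat c_Q\big)\cdot(\E\bar q-\bar q)\big]\leq C\epsilon .
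\]
Together with (\ref{near constant path}), this proves (\ref{criterion}) for $s=r^2$. Hence (\ref{criterion conclusion}) holds.

\emph{Step 6: comparison with a mollification.} Let $\rho$ be a standard mollifier of radius $Rr$, and let $A_s(x):=(\rho*\partial_{xx}u_s)(x)$. The equation gives $\sup|\E u_s-u_0|\leq Cs$. Putting both derivatives on $\rho$, we find
\[
|\E A_s(x)-A_0(x)|\leq Cs(Rr)^{-2}\leq C\epsilon,\qquad s\leq2r^2 .
\]
On the other hand, (\ref{near constant}) gives $r^{-2}\int_{r^2}^{2r^2}\E|A_s(x)-\bar\Gamma|\,ds\leq C\epsilon$. So $|A_0(x)-\E\bar\Gamma|\leq C\epsilon$, and (\ref{criterion conclusion}) implies $|\partial_{xx}u_0(x)-A_0(x)|\leq C\epsilon$.

The same estimate holds at $x'$, with the same mollifier. The function $A_0$ has Lipschitz constant at most $C/r\leq C/r_n$. Therefore
\[
|\partial_{xx}u_0(x)-\partial_{xx}u_0(x')|\leq C\epsilon+C|x-x'|/r_n .
\]
Since $\epsilon$ is arbitrary, this and (\ref{short horizon}) prove the theorem.
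\end{proof}

\section{Propagation of the monotonicity}
In this section and the next, Assumption \ref{FG} holds, and constants depend only on $d,T,\beta,H,F,G$. The fields $f[m]$ and $g[m]$ are bounded in every $\X_k$ and $\G_k$, uniformly in $m$. So every solution of the MFG system is smooth by Lemma \ref{bootstrap}, and satisfies $|Ju|+|c[u]|\leq C$ by Proposition \ref{C11}.

The computation below is the duality argument of Lasry and Lions \cite{LL}, with the coercive term retained as in \cite{LLMS}. Its constants use no information on $u$ beyond the bound on $Ju$.

\begin{theorem}\label{propagation}
For $i=1,2$, let $(u^i,m^i)$ solve the MFG system from $(t_0,z^i,\mu^i)$, and let $c^i$ be its coefficient field. Then, for some $\kappa>0$ and $C$,
\begin{equation}\label{monotonicity inequality}
\kappa\,\E\int_{t_0}^T\big\langle|c^1_s-c^2_s|^2,m^1_s+m^2_s\big\rangle\,ds\leq\langle u^1_{t_0}-u^2_{t_0},\mu^1-\mu^2\rangle+C|z^1-z^2| .
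\end{equation}
In particular, if $V$ is an admissible classical solution, then $V(t,\cdot,\cdot)$ is Lasry-Lions monotone for every $t$.
\end{theorem}
\begin{proof}
We first recall the standard cocoercivity inequality. For $q,q'$ in a fixed ball,
\begin{equation}\label{cocoercive}
\mathcal{B}(q'):=H(x,q)+\partial_qH(x,q)\cdot(q'-q)-H(x,q')\geq\kappa\,|\partial_qH(x,q)-\partial_qH(x,q')|^2 .
\end{equation}
Indeed, $\mathcal{B}\geq0$ everywhere by concavity, and $\nabla\mathcal{B}(q')=\partial_qH(x,q)-\partial_qH(x,q')$ is bounded. Let $K\geq1$ bound $\partial_{qq}H$ on a ball containing all the points $q'-\theta\nabla\mathcal{B}(q')$, $\theta\in[0,1]$. Then
\[
0\leq\mathcal{B}\big(q'-K^{-1}\nabla\mathcal{B}(q')\big)\leq\mathcal{B}(q')-(2K)^{-1}|\nabla\mathcal{B}(q')|^2 .
\]

Write $H^i:=H(\cdot+Z^i,Ju^i)$, and let $f^i,g^i$ be the data of $u^i$. Formula (\ref{IW}) for $u^i$ along the $c^j$-diffusion gives
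\[
\langle u^i_{t_0},\mu^j\rangle=\E\Big[\langle g^i,m^j_T\rangle+\int_{t_0}^T\langle H^i+f^i-c^j\cdot Ju^i,m^j\rangle\,ds\Big].
\]
Combining the four identities, we get
\[
\begin{aligned}
\langle u^1_{t_0}-u^2_{t_0},\mu^1-\mu^2\rangle={}&\E\langle g^1-g^2,m^1_T-m^2_T\rangle+\E\int_{t_0}^T\langle f^1-f^2,m^1-m^2\rangle\,ds\\
&+\E\int_{t_0}^T\big\langle H^1+c^1\cdot(Ju^2-Ju^1)-H^2,m^1\big\rangle\,ds\\
&+\E\int_{t_0}^T\big\langle H^2+c^2\cdot(Ju^1-Ju^2)-H^1,m^2\big\rangle\,ds .
\end{aligned}
\]
Replace $Z^2$ by $Z^1$ in the formulas defining $H^2,c^2,f^2,g^2$, keeping $u^2$ and $m^2$ fixed. Since $Z^1-Z^2=z^1-z^2$, this changes the right side above, and also the left side of (\ref{monotonicity inequality}), by at most $C|z^1-z^2|$. After the replacement, the first two terms are nonnegative by the monotonicity of $G$ and $F$, and (\ref{cocoercive}) applies to the last two. This proves (\ref{monotonicity inequality}). For the last assertion, take $z^1=z^2=0$ and use (\ref{decoupling}).
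\end{proof}

\section{The uniform estimates in the state and measure variables}
Throughout this section, $V$ is an admissible classical solution on $[T_0,T]$. The constants depend neither on $T_0$ nor on the Lipschitz constant in the definition of admissibility.

\subsection{The regularity in the state variable}
\begin{theorem}\label{x regularity}
For every $k$ there is $C_k$ such that $\|V(t,\cdot,\mu)\|_k\leq C_k$ for all $(t,\mu)\in[T_0,T]\times\cP$.
\end{theorem}
\begin{proof}
Let $(u,m)$ be the solution from $(t_0,0,\mu)$ given by $V$, and let $c:=c[u]$. We verify the two conditions of Theorem \ref{EK}. Since $c$ is bounded,
\begin{equation}\label{speed}
|\langle\phi,m_t-\mu\rangle|=\Big|\int_{t_0}^t\langle c_s\cdot J\phi,m_s\rangle\,ds\Big|\leq C(t-t_0)\sup|J\phi|
\end{equation}
for every path and every $\phi\in\cH_2$. With $\hat g:=G(\cdot,\mu)$, it follows that $\E\|g[m]-\hat g\|_{\cH_2}\leq C\sqrt{T-t_0}$.

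Let $t':=t_0+\tau<T$. Let $(\hat u,\hat m)$ be the solution from $(t',0,\mu)$ given by $V$, and let $\hat c$ be its coefficient field. It depends only on the increments of $B^0$ after $t'$. When the path is frozen up to $t'$, the pair $(u,m)$ is a solution from $(t',Z_{t'},m_{t'})$. Theorem \ref{propagation} and (\ref{speed}) give
\[
\kappa\,\E_{t'}\int_{t'}^T\langle|c_s-\hat c_s|^2,m_s\rangle\,ds\leq\langle u_{t'}-\hat u_{t'},m_{t'}-\mu\rangle+C|Z_{t'}|\leq C(\tau+|Z_{t'}|).
\]
Therefore $\E\int_{t'}^T\langle|c_s-\hat c_s|,m_s\rangle\,ds\leq C\tau^{1/4}$. Apply (\ref{occupation global}) path by path on $[t',T]$, with initial law $m_{t'}$. We obtain
\[
\E\int_{t'}^T\int_{\T}|c-\hat c|\leq C\inf_{0<\epsilon<1}\big(\epsilon+C_\epsilon\tau^{1/4}\big).
\]
The right side plus $C\sqrt\tau$ is a modulus $\varpi(\tau)$ for which (a) and (b) hold.

By Theorem \ref{EK}, the functions $\partial_{xx}V(t_0,\cdot,\mu)$ have a common modulus of continuity, for all $(t_0,\mu)$. By (\ref{decoupling}), so do the functions $\partial_{xx}u_t$, for all $t$ and all paths. Lemma \ref{bootstrap} completes the proof.
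\end{proof}

\subsection{The Lipschitz continuity in the measure variable}
Let $c,c'$ be elliptic, and let $m_t=(P^c_{t_0,t})^*\mu$ and $m'_t=(P^{c'}_{t_0,t})^*\mu'$. For $\phi\in\cH_2$, apply It\^o's formula to $P^c_{s,t}\phi$ along the $c'$-diffusion, with the path of $B^0$ fixed. This gives
\begin{equation}\label{duality}
\langle\phi,m'_t-m_t\rangle=\langle P^c_{t_0,t}\phi,\mu'-\mu\rangle+\int_{t_0}^t\big\langle(c'_s-c_s)\cdot JP^c_{s,t}\phi,m'_s\big\rangle\,ds .
\end{equation}
By Proposition \ref{linear}(i), with a constant that depends on $\|c\|_0$,
\begin{equation}\label{FP stability}
\sup_t\|m'_t-m_t\|_*\leq C\|\mu'-\mu\|_*+C\int_{t_0}^T\langle|c'_s-c_s|,m'_s\rangle\,ds .
\end{equation}
Similarly, if $u,u'\in\X_2$ solve (\ref{HJB}) with the same $Z$ and with data $(f,g)$ and $(f',g')$, then
\begin{equation}\label{HJB stability}
u'-u=\cR^{\bar c}(f'-f,g'-g),\qquad\bar c:=\int_0^1c[u+\theta(u'-u)]\,d\theta .
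\end{equation}

\begin{theorem}\label{Lipschitz}
For all $t_0\in[T_0,T]$ and $\mu^1,\mu^2\in\cP$,
\[
\|V(t_0,\cdot,\mu^1)-V(t_0,\cdot,\mu^2)\|_2\leq C\|\mu^1-\mu^2\|_*\leq CW_1(\mu^1,\mu^2).
\]
\end{theorem}
\begin{proof}
Let $(u^i,m^i)$ be the solutions from $(t_0,0,\mu^i)$ given by $V$. Put $N:=\|u^1_{t_0}-u^2_{t_0}\|_2$ and $\varrho:=\|\mu^1-\mu^2\|_*$. By Theorem \ref{x regularity}, the fields $c^1,c^2,\bar c$ are bounded in $\X_0$ by a constant $C$. Theorem \ref{propagation} gives
\[
\E\int_{t_0}^T\langle|c^1_s-c^2_s|^2,m^2_s\rangle\,ds\leq CN\varrho .
\]
Use (\ref{HJB stability}) with the pathwise representation of Lemma \ref{linear BSPDE}, and then (\ref{FP stability}). We get
\[
N\leq C\,\E\sup_t\|m^1_t-m^2_t\|_*\leq C\varrho+C\sqrt{N\varrho}.
\]
Hence $N\leq C\varrho$.
\end{proof}

\section{Global well-posedness of the master equation}
We need a local existence theorem whose time step depends only on the quantities bounded in Section 5. We begin with the HJB equation.

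\begin{lemma}\label{local HJB}
For each $K>0$ there are $\delta_1>0$ and $C_K$, depending only on $K,d,T,H$, with the following property. If $T-t_0\leq\delta_1$ and $f,g$ are smooth with $\|f\|_4,\|g\|_4\leq K$, then (\ref{HJB}) has a unique solution $u=\cU(f,g)\in\X_2$, and $\|u\|_2\leq C_K$.

On any set of such data that is bounded in all the norms $\|\cdot\|_k$, the map $\cU$ is of class $\cC^{2,1}$ from $\X_k\times\G_k$ to $\X_k$, for each $k\geq2$. For $k=2$, its Lipschitz constant and the norm of its derivative are at most $C_K$.
\end{lemma}
\begin{proof}
We linearize around the adapted field $\hat u_t:=\E_tg$. Let $\hat c:=c[\hat u]$ and $\hat h:=H(\cdot+Z,J\hat u)+f$, so that $\|\hat c\|_2+\|\hat h\|_2\leq C_K$. Then $u=\hat u+w$ solves (\ref{HJB}) if and only if
\[
w=\cR^{\hat c}\big(\hat h+\mathcal{N}(w),0\big),\qquad\mathcal{N}(w):=H(\cdot+Z,J\hat u+Jw)-H(\cdot+Z,J\hat u)-\hat c\cdot Jw .
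\]
The formula in Proposition \ref{linear}(i) gives $\|\cR^{\hat c}(\hat h,0)\|_2\leq C_K\delta_1$. On the unit ball of $\X_2$, Taylor's formula gives
\[
\|\mathcal{N}(w)-\mathcal{N}(w')\|_0\leq C_K(\|w\|_2+\|w'\|_2)\|w-w'\|_2 .
\]
So the equation for $w$ is solved by contraction in a small ball of $\X_2$, provided that $\delta_1$ is small. Uniqueness follows from (\ref{HJB stability}). By Lemma \ref{bootstrap}, the solutions are bounded in every $\X_k$ on the sets under consideration. The Lipschitz bounds then follow from (\ref{HJB stability}).

H\"older spaces are algebras and $H$ is smooth. Hence $u\mapsto c[u]$ belongs to every class $\cC^{j,1}$ from bounded subsets of $\X_k$ to $\X_{k-2}$. Next,
\begin{equation}\label{resolvent}
\cR^{c'}(h,\phi)-\cR^c(h,\phi)=\cR^{c'}\big((c'-c)\cdot J\cR^c(h,\phi),0\big).
\end{equation}
So $c\mapsto\cR^c\in\mathcal{L}(\X_{k-2}\times\G_k,\X_k)$ is Lipschitz on bounded sets of elliptic fields in $\X_{k-2}$, and it has a derivative that is a bilinear expression in $\cR^c$. By induction it belongs to every class $\cC^{j,1}$. Now (\ref{HJB stability}) shows that $D\cU(f,g)=\cR^{c[\cU(f,g)]}$, with a quadratic remainder. Thus $\cU\in\cC^{j,1}$ implies $\cU\in\cC^{j+1,1}$, and the lemma follows.
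\end{proof}

\begin{theorem}\label{local}
Let $F$ and $G$ be regular, bounded by $K$ in $\cH_4$, and $K$-Lipschitz from $\|\cdot\|_*$ to $\|\cdot\|_2$. There is $\delta>0$, depending only on $K,d,H$ and an upper bound for $T$, such that if $T-T_0\leq\delta$, then (\ref{master}) has a unique admissible classical solution $V$ on $[T_0,T]$. Moreover, $V(t,\cdot,\cdot)$ is regular, with bounds that are uniform in $t$.
\end{theorem}
\begin{proof}
\emph{Step 1: the MFG system.} Take $\delta\leq\delta_1$, and fix $t_0\in[T_0,T]$ and $z$. Let $\X_*$ be the Banach space of bounded progressively measurable $\cH_*$-valued processes, with the supremum norm. The set $\mathbb{M}$ of progressively measurable $\cP$-valued processes is a closed bounded subset of a translate of $\X_*$. Define
\[
\Psi(\mu,c)_t:=(P^c_{t_0,t})^*\mu,\qquad\Phi(\mu,m):=\Psi\big(\mu,c[\cU(f[m],g[m])]\big).
\]
Solutions of (\ref{system}) correspond exactly to fixed points of $\Phi(\mu,\cdot)$ in $\mathbb{M}$.

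Since translations are isometries, $m\mapsto(f[m],g[m])$ is of class $\cC^{2,1}$ into each $\X_k\times\G_k$. For $k=2$, the Lipschitz constant and the derivative of each component are bounded by $K$, by Remark \ref{operator norm}.

The pathwise version of (\ref{resolvent}) shows that $c\mapsto P^c_{t_0,t}\in\mathcal{L}(\cH_2,\cH_2)$ belongs to every class $\cC^{j,1}$ on sets of elliptic coefficients bounded in $\cH_0$, uniformly in $t$ and in the path. This remains true with the ellipticity constants $\lambda/2$ and $2\Lambda$. So the derivatives of $\Psi$ are norm limits of difference quotients of measures, and they take their values in $\X_*$. Thus $\Psi$ is of class $\cC^{2,1}$. By (\ref{duality}), its Lipschitz constant in $c$ and the norm of $D_c\Psi$ are at most $C_K\delta$ on the coefficients that occur in $\Phi$.

By Lemma \ref{local HJB} and the chain rule, $\Phi$ is of class $\cC^{2,1}$ on $\cP\times\mathbb{M}$. Its Lipschitz constant in $m$ and the norm of $D_m\Phi$ are at most $C_K\delta$. Choose $\delta$ so that $C_K\delta\leq1/2$. Then there is a unique fixed point $m(\mu)$, and it is Lipschitz in $\mu$. Expanding the fixed point equation gives
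\[
Dm(\mu)=\big[(I-D_m\Phi)^{-1}D_\mu\Phi\big](\mu,m(\mu)),
\]
with a quadratic remainder. This formula shows first that $m(\cdot)\in\cC^{1,1}$, and then that $m(\cdot)\in\cC^{2,1}$.

\emph{Step 2: the definition and continuity of $V$.} Let $V(t_0,\cdot,\mu):=u_{t_0}$, where $(u,m)$ is the solution from $(t_0,0,\mu)$. By Step 1 and Lemma \ref{local HJB}, $V(t_0,\cdot,\cdot)$ is regular, uniformly in $t_0$.

If $(u,m)$ is the solution from $(t_0,z,\mu)$, then $(u(\cdot-z),S_zm)$ is the solution from $(t_0,0,S_z\mu)$. Freezing the path up to $t$ gives the solution from $(t,Z_t,m_t)$. By uniqueness, (\ref{decoupling}) therefore holds. In particular, for $z=0$ and $t>t_0$,
\begin{equation}\label{DPP}
V(t_0,x,\mu)=\E\Big[V(t,x+Z_t,S_{Z_t}m_t)+\int_{t_0}^t\big(H(x+Z_s,Ju_s(x))+f[m]_s(x)\big)ds\Big].
\end{equation}
As in (\ref{speed}), $\|m_t-\mu\|_*\leq C(t-t_0)$. Hence
\[
\|V(t,\cdot,\mu)-V(t_0,\cdot,\mu)\|_k\leq C_k\sqrt{t-t_0}.
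\]
For $\mu,\mu'\in\cP$, the function $DV(t,\mu)(\mu'-\mu)$ is a limit of difference quotients, uniformly in $t$, so it is continuous in $t$. The differences $\mu'-\mu$ span a dense subspace of $\cH_*$, and $DV$ is bounded. So $t\mapsto DV(t,\mu)\nu\in\cH_k$ is continuous for each $\nu\in\cH_*$. The same argument, applied to $DV(t,\cdot)\nu$, treats $D^2V(t,\mu)(\nu',\nu)$. Both operators are Lipschitz in $\mu$, uniformly in $t$. By (\ref{Lions derivatives}), all the space and measure derivatives in (\ref{master}) are jointly continuous.

\emph{Step 3: the equation.} Fix $(t_0,x,\mu)$ with $t_0<T$, and let $t=t_0+\theta$. Put
\[
W(t,z):=V(t,x+z,S_z\mu),\qquad\phi_{t,z}(\tilde x):=\frac{\delta V}{\delta\mu}(t,x+z,S_z\mu,\tilde x+z).
\]
A first order expansion in the measure gives, for every path,
\[
V(t,x+Z_t,S_{Z_t}m_t)=W(t,Z_t)+\int_{t_0}^t\big\langle c[u]_s\cdot J\phi_{t,Z_t},m_s\big\rangle\,ds+O(\theta^2).
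\]
By (\ref{decoupling}) and Step 2, the integral divided by $\theta$ converges boundedly to the first integral in (\ref{nonlocal}) as $\theta\downarrow0$. The function $W$ is twice differentiable in $z$, with jointly continuous derivatives. Therefore
\[
\theta^{-1}\E[W(t,Z_t)-W(t,0)]\longrightarrow\frac{\beta^2}{2}\Delta_zW(t_0,0).
\]
By the chain rule, this limit is $\frac{\beta^2}{2}\tr(\partial_{xx}V)$ plus the last line of (\ref{nonlocal}). Inserting these limits in (\ref{DPP}), we see that $V$ has a right derivative in time and that this derivative satisfies (\ref{master}). It is therefore continuous. A continuous function with a continuous right derivative is continuously differentiable. So $V$ is a classical solution, and it is admissible because it is regular uniformly in $t$.

\emph{Step 4: uniqueness.} By Section \ref{system section}, any admissible classical solution $V'$ produces a solution of the MFG system from $(t_0,0,\mu)$ with $u_{t_0}=V'(t_0,\cdot,\mu)$. That solution is unique by Step 1, so $V'=V$.
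\end{proof}

We can now prove the main result.

\begin{theorem}\label{global}
Let $d\geq1$, $T>0$ and $\beta\geq0$, and let Assumptions \ref{FG} and \ref{H} hold. Then the master equation (\ref{master}) has a unique classical solution $V$ on $[0,T]$ for which $\partial_xV$ and $\partial_{xx}V$ are Lipschitz in $(x,\mu)$, uniformly in $t$. The function $V(t,\cdot,\cdot)$ is Lasry-Lions monotone and regular, with bounds that are uniform in $t$. For every $(t_0,z,\mu)$, the MFG system (\ref{system}) has a solution satisfying (\ref{decoupling}), and it is the only solution up to modification.
\end{theorem}
\begin{proof}
Let $K$ be larger than the constant $C_4$ of Theorem \ref{x regularity}, the constant of Theorem \ref{Lipschitz}, and the corresponding bounds for $F$ and $G$. Let $\delta$ be given by Theorem \ref{local} for this $K$. That theorem provides a solution on $[(T-\delta)^+,T]$.

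Suppose that an admissible classical solution $V$, regular uniformly in $t$, has been constructed on $[T_0,T]$ with $T_0>0$. By Theorems \ref{x regularity} and \ref{Lipschitz}, the function $V(T_0,\cdot,\cdot)$ satisfies the hypotheses of Theorem \ref{local} with the same $K$. Taking it as a terminal condition at time $T_0$, we obtain a solution on $[(T_0-\delta)^+,T_0]$. At $T_0$ the space and measure derivatives of the two pieces agree, and so do their time derivatives, by the equation. Together the pieces form an admissible classical solution on $[(T_0-\delta)^+,T]$, again regular uniformly in $t$. Finitely many steps reach time $0$.

The local uniqueness in Theorem \ref{local}, applied successively on the same intervals, gives global uniqueness. Monotonicity follows from Theorem \ref{propagation}.

Section \ref{system section} provides a solution of the MFG system satisfying (\ref{decoupling}). For two solutions with the same initial data, (\ref{monotonicity inequality}) gives $\int_{t_0}^T\langle|c^1_s-c^2_s|,m^2_s\rangle\,ds=0$ almost surely. Then $m^1=m^2$ almost surely, by (\ref{FP stability}). Finally, (\ref{HJB stability}) and Lemma \ref{linear BSPDE} give $u^1_t=u^2_t$ almost surely, for each $t$.
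\end{proof}

\end{document}
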